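\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\CC{\mathbb C}
\def\Sph{\mathbb S}
\def\Cone{\mathcal C}
\def\SL{\operatorname{SL}}
\def\Aut{\operatorname{Aut}}
\def\Hom{\operatorname{Hom}}
\def\VFG{\operatorname{VFG}}
\def\cl{\operatorname{cl}}
\def\Fr{\operatorname{Fr}}
\def\interior{\operatorname{int}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\title{Deforming and filling convex projective orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The openness theorem of Cooper, Long and Tillmann for properly convex manifolds with generalized cusps applies to deformations with real peripheral eigenvalues. We remove this restriction. In every dimension, a nearby representation whose cusps stay real or close up is the holonomy of a properly convex Dehn filling. In dimension at least three, when there is no boundary, we determine all nearby representations that preserve a properly convex domain. We also prove an openness theorem with no condition on the groups of the ends.
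\end{abstract}

\maketitle

Let $V=\R^{n+1}$ with $n\ge2$, let $\Sph^n$ be the sphere of rays in $V$, and let $G=\SL_\pm(V)$. A {\em domain} is a non-empty open convex set $\Omega\subset\Sph^n$ whose closure contains no antipodal pair, and $\Aut(\Omega)$ is its stabilizer in $G$. A representation into $G$ is {\em convex} if it preserves a domain. A smooth hypersurface is {\em Hessian-convex} if its second fundamental form is definite.

Koszul \cite{Kos} showed that every representation near the holonomy of a closed properly convex manifold is again such a holonomy. Cooper, Long and Tillmann \cite[Theorem 0.2]{CLT} extended this to manifolds $M$ with compact strictly convex boundary whose ends are generalized cusps. They prove openness inside the set $\VFG(M)$ of representations for which each peripheral group has a subgroup of bounded index that is triangular over $\R$. (Some bound is needed, since a parabolic is a limit of rotations of finite order.) For $M$ without boundary, and under a mild condition on $\pi_1M$, Cooper and Tillmann \cite{CT} showed that the holonomies form a union of components of $\VFG(M)$.

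Neither result describes a representation outside $\VFG(M)$. Yet the holonomies of Thurston's long hyperbolic Dehn fillings lie there. This paper treats a full neighborhood of the holonomy in the representation variety. Orbifolds appear in the answer, so we allow them from the start.

\begin{definition}\label{cuspdef}
Let $t:\R^{n-1}\to\mathfrak{sl}(V)$ be a linear map whose values commute and have real eigenvalues. Suppose $T=\exp t(\R^{n-1})$ has an orbit in $\Sph^n$ that is a Hessian-convex hypersurface. The convex hull $B$ of this orbit is a {\em horoball}. A {\em cusp} is a quotient $B/P$, where $P\subset G$ is a discrete group that preserves $B$, and $\Lambda=P\cap T$ is a lattice in $T$ and has finite index in $P$.

Let $\Gamma\subset\Aut(\Omega)$ be discrete. Let $W\subset\Omega$ be a relatively closed, convex, $\Gamma$-invariant $n$-manifold whose boundary is empty or Hessian-convex. The orbifold $M=W/\Gamma$ is {\em tame} if it is the union of a compact suborbifold containing $\partial M$ and finitely many ends $E_i\cong\Sigma_i\times[0,\infty)$, with each $\Sigma_i$ a closed orbifold. It is {\em cusped} if, in addition, each end is a cusp. The {\em holonomy} $\rho:\Gamma\to G$ is the inclusion.
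\end{definition}

Every holonomy considered in \cite[Theorem 0.2]{CLT} belongs to a cusped structure on the same manifold. To get one, replace each end by the convex hull of its boundary \cite[6.5]{CLT}, and shrink $\partial M$ \cite[8.3]{CLT}. The first step preserves convexity, because a segment with both endpoints in that hull stays in it. Each end then has a neighborhood that is a cusp, by \cite[6.22--6.25]{CLT} and the classification of Ballas, Cooper and Leitner \cite{BCL}.

Identify $T$ with $\R^{n-1}$. Then $P$ acts on $\partial B\cong\R^{n-1}$ as a crystallographic group. Suppose $0\ne m\in\Lambda$ generates a normal subgroup of $P$. The action of $P/\Z m$ on $\R^{n-1}/\Z m\cong S^1\times\R^{n-2}$ extends radially over $D^2\times\R^{n-2}$. {\em Dehn filling along $m$} replaces the cusp by the compact quotient. For $P=\Lambda$ and $m$ primitive this attaches $D^2\times T^{n-2}$ in the usual way. Any set of cusps may be filled, including the empty set.

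If $\sigma$ is near $\rho$, then taking logarithms extends $\sigma|\Lambda$ to a homomorphism $\hat\sigma:\R^{n-1}\to G$. The cusp is {\em real} for $\sigma$ if all eigenvalues of $\hat\sigma$ are real. A vector $m\in\R^{n-1}$ is a {\em meridian} if $V$ is the sum of an invariant plane and an invariant complement such that, as $s$ runs from $0$ to $1$, the map $\hat\sigma(sm)$ is scalar on the complement and turns the plane exactly once. The cusp {\em closes up} if $m\in\Lambda$ and $\sigma(m)=I$.

Suppose $\sigma_j\to\rho$ and $H\subset\Gamma$ is a subgroup. We say $\sigma_j|H$ {\em converges geometrically} if for each compact $C\subset G$ there is a finite $J\subset H$ with $\sigma_j(H)\cap C\subset\sigma_j(J)$ for all large $j$. This forces $\sigma_j(H)$ to be discrete for large $j$.

\begin{theorem}[Filling theorem]\label{filling}
Suppose $M$ is cusped. There is a neighborhood $\mathcal U$ of $\rho$ in $\Hom(\Gamma,G)$ such that every $\sigma\in\mathcal U$ satisfies the following.
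\begin{itemize}
\item[(1)] Each cusp is either real or has a meridian, which is unique up to sign.
\item[(2)] If $\sigma$ is convex, then $\hat\sigma(m)=I$ for every meridian $m$.
\item[(3)] If every cusp is real or closes up, then $\sigma$ is the holonomy of a properly convex structure on the Dehn filling of $M$ along the meridians. Its boundary is Hessian-convex and its ends are cusps.
\end{itemize}
If $\sigma_j\to\rho$, then the hypothesis of (3) holds for all large $j$ if and only if $\sigma_j$ is convex for all large $j$ and converges geometrically on $\Gamma$.
\end{theorem}

The case of (3) in which every cusp is real is the theorem of Cooper, Long and Tillmann. There is a further source of convex representations: if $M$ covers $M'$, one may fill $M'$ and restrict the holonomy to $\Gamma$. The main theorem says that, once immersions are allowed in place of coverings, the only others come from hyperbolic geometry in dimension three.

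\begin{theorem}[Main theorem]\label{main}
Suppose $M=\Omega/\Gamma$ is cusped, has no boundary, and has dimension $n\ge3$. There is a neighborhood of $\rho$ in $\Hom(\Gamma,G)$ in which $\sigma$ is convex if and only if one of the following holds.
\begin{itemize}
\item[(a)] There is a cusped orbifold $M'=\Omega'/\Gamma'$ without boundary, with $\Gamma\subset\Gamma'$ and $\Omega\subset\Omega'$ and $M\to M'$ onto, such that $\sigma$ is the restriction of the holonomy of a properly convex structure on a Dehn filling of $M'$.
\item[(b)] $M$ is a hyperbolic $3$-orbifold of finite volume and $\sigma$ preserves an ellipsoid.
\end{itemize}
If no cusp has diagonalizable $T$, then $M\to M'$ can be taken to be a finite covering.
\end{theorem}

By \cite{BCL} the last sentence applies whenever $M$ has finite volume. Part of the conclusion survives for surfaces and in the presence of boundary.

\begin{theorem}\label{discrete}
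Suppose $M$ is cusped and $\Gamma$ is not virtually abelian. Then every convex $\sigma$ close enough to $\rho$ has discrete image, unless both $\rho$ and $\sigma$ preserve ellipsoids.
\end{theorem}

The picture behind these results can be seen when $n=2$. The flow generated by a parabolic moves points along conics. For a nearby matrix with real eigenvalues the orbits are convex arcs, which again bound cusps. For a nearby matrix with non-real eigenvalues they are logarithmic spirals. A spiral is locally convex, but it bounds a convex set only when it is a circle. The deformed cusp then develops onto a punctured disc, and the puncture can be filled if the angle of rotation divides $2\pi$. In higher dimensions one might expect several planes to rotate at once. This does not happen. The peripheral group generates an algebra that carries a Lorentzian form, and such a form leaves room for only one complex factor.

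Section \ref{sec:convexity} collects facts about convexity functions. Section \ref{sec:ends} uses them to prove the next theorem. Here $\widetilde E_i$ is a component of the preimage of $E_i$ in $W$, and $P_i$ is its stabilizer. Convergence of convex sets always means Hausdorff convergence of their closures.

\begin{theorem}[Extension theorem]\label{extension}
Suppose $M=W/\Gamma$ is tame and $\sigma_j\to\rho$. Suppose, for each end, that $\sigma_j|P_i$ converges geometrically and preserves a domain $\Omega_{ij}$, and that $\Omega_{ij}$ converges to a domain $\Omega_i$ with $\widetilde E_i\subset\Omega_i\subset\Omega$. Then for large $j$ there is a properly convex orbifold $W_j/\sigma_j(\Gamma)$, obtained from $M$ by replacing each end with a suborbifold of $\Omega_{ij}/\sigma_j(P_i)$. Moreover $W_j\to W$, and $\sigma_j$ converges geometrically on $\Gamma$.
\end{theorem}

In contrast to \cite[Theorem 0.3]{CLT}, the ends need not be convex or $\pi_1$-injective, and their topology may change. For faithful $\sigma_j$ the hypotheses are also necessary for the conclusion, as one sees by taking $\Omega_{ij}=\interior W_j$.

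Section \ref{sec:algebra} classifies all small deformations of a cusp group, and Section \ref{sec:filling} deduces (\ref{filling}). Section \ref{sec:domains} studies the domains preserved by $\Gamma$, and Section \ref{sec:main} proves (\ref{main}) and (\ref{discrete}). The last two sections use only Section \ref{sec:algebra}, the facts (B) and (\ref{extra}) below, and the statement of (\ref{filling}).

Convex projective Dehn fillings were constructed by Choi, Lee and Marquis \cite{CLM} for certain Coxeter orbifolds of dimensions $4$ to $7$, and by Lee, Marquis and Riolo \cite{LMR} for a $4$-manifold. Ballas, Danciger, Lee and Marquis \cite{BDLM} have announced a theory of convex projective filling for hyperbolic $3$-manifolds, and in that setting (\ref{filling}) should be regarded as overlapping their work. Weisman \cite{Wei} proved a Dehn filling theorem for extended geometrically finite representations, under a dynamical hypothesis on the peripheral groups. His conclusions are group-theoretic and dynamical, and he asks what can be said about topology. Theorem (\ref{filling}) gives an answer in the present setting.

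The gluing of convexity functions in Sections \ref{sec:convexity} and \ref{sec:ends} follows the strategy of \cite{CLT}. Encoding an abelian projective action by a commutative algebra is the correspondence of Hassett and Tschinkel \cite{HT}; see \cite{AP} for hypersurface orbits. The real normal forms in (\ref{normal}) are those of \cite{BCL}. Passing to geometric limits, as in Section \ref{sec:main}, is the method of J{\o}rgensen and Thurston \cite{Th1}. Claim 2 of (\ref{overgroup}) is modeled on results of Benoist \cite{Ben} and Bobb \cite{Bobb} for divisible domains.

We do not decide which meridians occur for a given $M$, so the question in \cite{CLM} of whether almost all fillings of some hyperbolic manifold of dimension at least $4$ are convex is not settled here. Cusps with non-compact cross-section are not treated.

\section{Convexity Functions}\label{sec:convexity}

For $X\subset\Sph^n$ let $\Cone X\subset V\setminus0$ be the cone over $X$. The cones over the charts of a projective orbifold $X$ fit together to form its tautological bundle, also written $\Cone X$. A {\em convexity function} is a smooth function $c:\Cone X\to\R$ with $c(sq)=c(q)-\log s$ for $s>0$ and with positive definite Hessian $D^2c$. It is {\em complete} if $D^2c$ is a complete metric.

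\begin{theorem}[{\cite[3.4]{CLT}, after Koszul}]\label{criterion}
If a connected projective orbifold with locally convex boundary has a complete convexity function, then its developing map is a diffeomorphism onto a properly convex set. In particular its holonomy is discrete and faithful.
\end{theorem}

The reference treats manifolds. It applies to the universal cover of a projective orbifold, which is a manifold \cite{Th1,Choi}.

For a domain $\Omega$ set $c_\Omega(q)=(n+1)^{-1}\log\int e^{-\psi(q)}d\psi$, where the integral is over the dual cone of $\Cone\Omega$. We write $d_\Omega$ for the Hilbert metric. The following facts are standard; see \cite{Vin,Benz} and \cite[\S4, \S9]{CLT}.
\begin{itemize}
\item[(A)] The function $c_\Omega$ is a complete convexity function that tends to $\infty$ at the frontier of $\Cone\Omega$, and $c_{g\Omega}\circ g=c_\Omega$ for $g\in G$. If $\Omega'\subsetneq\Omega$ then $c_{\Omega'}>c_\Omega$ on $\Cone\Omega'$. If $\Omega_j\to\Omega$ then $c_{\Omega_j}\to c_\Omega$ in $C^\infty$ on compact subsets of $\Cone\Omega$.
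\item[(B)] The group $G$ acts properly and cocompactly on the space of pairs $(\Omega,q)$ with $\Omega$ a domain and $q\in\Omega$.
\end{itemize}

\begin{lemma}[blending]\label{blend}
Suppose $M$ is tame and $\Omega_i$ is a $P_i$-invariant domain with $\widetilde E_i\subset\Omega_i\subset\Omega$ for each $i$. Then there is a $\Gamma$-invariant convexity function $c$ on $\Cone\Omega$ such that $c-c_\Omega$ is bounded, and $c-c_{\Omega_i}$ is constant on the part of $\Cone\widetilde E_i$ that lies outside a compact subset of $E_i$.
\end{lemma}

\begin{proof}
We modify $c_\Omega$ over one end $E_i$ at a time, and may assume $\Omega_i\ne\Omega$. Then $\eta=c_{\Omega_i}-c_\Omega$ is positive, and invariant under $P_i$ and under scaling. Put $Q=D^2c_\Omega$.

{\bf Claim.} {\em The function $\eta$ tends to $0$ at infinity in $E_i$. Outside a compact subset of $E_i$ we have $|D^2\eta|\le Q/4$ and $d\eta^2\le\eta Q$.}

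Let $q_l\in\Cone\widetilde E_i$ leave every compact subset of $E_i$. Then $d_\Omega([q_l],\Omega\setminus\Omega_i)\to\infty$. By (B), after applying elements of $G$ and passing to a subsequence, $q_l=q$ is fixed and the images of $\Omega$ converge to a domain containing $[q]$. The images of $\Omega_i$ converge to the same domain. By (A), the transported functions $\eta_l$ tend to $0$ in $C^2$ on a Euclidean ball about $q$, while the transported forms $Q$ have a positive definite limit. Given $\delta>0$, for large $l$ we have $\|D^2\eta_l\|\le\delta$ on the ball, and $q-\nabla\eta_l(q)/\delta$ lies in the ball. Since $\eta_l\ge0$ at that point, Taylor's formula gives $\|\nabla\eta_l(q)\|^2\le2\delta\,\eta_l(q)$. This proves the claim.

Enlarge the compact set to contain a collar of $\partial E_i$, and let $\epsilon>0$ be the minimum of $\eta$ on it. Since $\int_0^\epsilon ds/s$ diverges, there is a smooth function $\theta$ on $[0,\infty)$ with
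$$\theta'=1\text{ near }0,\qquad\theta=0\text{ on }[\epsilon,\infty),\qquad0\le\theta'\le1,\qquad s|\theta''(s)|\le1/2.$$
Set $c=c_\Omega+\theta(\eta)$ over $\widetilde E_i$, and extend equivariantly. Wherever this changes $c_\Omega$ we have
$$D^2c=Q+\theta'(\eta)D^2\eta+\theta''(\eta)d\eta^2\ge Q/4.$$
Far out in the end, $\theta(\eta)=\eta+\theta(0)$ and so $c=c_{\Omega_i}+\theta(0)$.
\end{proof}

\section{Deforming Arbitrary Ends}\label{sec:ends}

This section proves a more precise form of (\ref{extension}). Let $K_s$ be the compact suborbifold of $M$ obtained by deleting every $\Sigma_i\times(s,\infty)$, and let $\widetilde K_s\subset W$ be its preimage.

Given $\sigma_j\to\rho$, a {\em comparison sequence} consists of smooth maps $D_j:\Cone\Omega\to V$ that are homogeneous of degree one, satisfy $D_j\circ\gamma=\sigma_j(\gamma)\circ D_j$ for $\gamma\in\Gamma$, and converge to the identity in $C^\infty$ on compact sets. Such a sequence always exists. Choose a smooth $\beta\ge0$ on $\Omega$ whose $\Gamma$-translates form a locally finite partition of unity, and put
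$$D_j(q)=\sum_{\gamma\in\Gamma}\beta(\gamma^{-1}[q])\,\sigma_j(\gamma)\gamma^{-1}q.$$
For fixed $s$ and large $j$, the map $D_j$ induces a local diffeomorphism $\widetilde K_s\to\Sph^n$. It therefore gives $K_s$ a projective structure with holonomy $\sigma_j$, in which $\partial M$ is still Hessian-convex.

\begin{proposition}\label{glue}
Assume the hypotheses of (\ref{extension}) and let $D_j$ be any comparison sequence. There is $r>0$ such that the following holds for large $j$. The map $D_j$ embeds $\Sigma_i\times r$ in $Z_{ij}=\Omega_{ij}/\sigma_j(P_i)$ as a separating hypersurface. Let $Y_{ij}$ be the closure of the side that faces away from $K_r$. Then
$$M_j=K_r\cup\bigcup_iY_{ij}$$
is a properly convex orbifold $W_j/\sigma_j(\Gamma)$, whose holonomy on $\pi_1K_r=\Gamma$ is $\sigma_j$. Moreover $W_j\to W$, and $\sigma_j$ converges geometrically on $\Gamma$.
\end{proposition}

\begin{proof}
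Take $c$ from (\ref{blend}). Choose $r$ so that $c-c_{\Omega_i}$ is a constant $\kappa_i$ over $\Sigma_i\times[r,\infty)$.

{\bf Claim 1.} {\em For each $s$ and all large $j$, the map $D_j$ induces an orbifold embedding of $N=\Sigma_i\times[0,s]$ in $Z_{ij}$.}

The preimage $\widetilde N\subset\widetilde E_i$ is $P_iC$ for a compact $C\subset\Omega_i$, so $D_j(\widetilde N)\subset\Omega_{ij}$ for large $j$. Suppose that, along a subsequence, $D_j(q_j)=\sigma_j(\gamma_j)D_j(q_j')$ with $q_j,q_j'\in C$ and $\gamma_j\in P_i$. By (B) the sequence $\sigma_j(\gamma_j)$ is bounded. By geometric convergence, along a further subsequence it equals $\sigma_j(\gamma)$ for a fixed $\gamma\in P_i$. Since $D_j$ is injective on $C\cup\gamma C$ for large $j$, we get $q_j=\gamma q_j'$. Hence for large $j$ the induced map is injective, and is surjective on local groups. It is injective on local groups because $D_j$ is a local diffeomorphism. This proves Claim 1.

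The preimage in $\Omega_{ij}$ of the embedded copy of $\Sigma_i\times r$ is the image under $D_j$ of a single lift. So it is a connected, properly embedded hypersurface with an invariant coorientation. As $\Omega_{ij}$ is contractible, this hypersurface has two sides, and each is invariant. Thus $Y_{ij}$ is defined and $M_j$ is a projective orbifold with holonomy group $\sigma_j(\Gamma)$. By Claim 1, for each $s$ the orbifold $K_s$ embeds projectively in $M_j$ when $j$ is large.

{\bf Claim 2.} {\em For large $j$ there is a complete convexity function $c_j$ on $M_j$.}

Use $D_j$ to identify the tautological bundle over $K_{r+1}$ with the original one. Let $c_j=c$ over $K_r$, and $c_j=c_{\Omega_{ij}}+\kappa_i$ over the part of $Y_{ij}$ beyond $\Sigma_i\times(r+1)$. Over $\Sigma_i\times[r,r+1]$ interpolate between these functions with a fixed cut-off. By (A), $c_{\Omega_{ij}}\circ D_j+\kappa_i\to c$ in $C^2$ there. The affine structures over $K_{r+1}$ also converge, so $D^2c_j>0$ for large $j$ by compactness. Outside a compact part of $M_j$, the metric is that of a closed subset of the complete orbifold $\Cone Z_{ij}$. This proves Claim 2.

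By (\ref{criterion}), $M_j=W_j/\sigma_j(\Gamma)$ is properly convex. Normalize the developing map to agree with $D_j$ on $\widetilde K_r$. For each $s$ and large $j$ we then have $D_j(\widetilde K_s)\subset W_j$. Also $c_j\circ D_j\to c$ in $C^1$ on compact subsets of $\Cone W$.

{\bf Claim 3.} $W_j\to W$.

Every point of $W$ is a limit of points of $W_j$. Conversely let $[q]$ be a limit point of the $W_j$. Then $[q]$ is on the inner side of every tangent hyperplane of $\partial W$, since these are limits of supporting hyperplanes of $W_j$. The function $f_j=e^{-c_j}$ is positive, homogeneous of degree one, and has convex superlevel sets. Hence it is concave, and each of its differentials is positive on $\Cone W_j$. So the concave function $f=e^{-c}$ satisfies $df_v(q)\ge0$ for every $v\in\Cone W$.

Suppose $[q]\notin\cl W$. Take a segment $v(s)$, $0\le s\le1$, in $V\setminus0$ from an interior point of $\Cone W$ to $q$. It leaves $\cl\Cone W$ at some time $s_0<1$. It cannot leave through $\Cone\partial W$, because the tangent hyperplane there would cut off $q$. So it leaves through the frontier of $\Cone\Omega$. Then $F(s)=f(v(s))$ is concave and decreases to $0$ as $s\to s_0$. For $s$ close to $s_0$ this gives
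$$df_{v(s)}(q)=F(s)+(1-s)F'(s)<0.$$
This contradiction proves Claim 3.

Finally suppose $g_j\in\sigma_j(\Gamma)$ converge to $g$ along a subsequence. By Claim 3, $g$ preserves $\interior W$. Fix $o\in\interior W$. There is a compact set $C$ in some $\widetilde K_s$ such that $o$ and $g_jo$ lie in $D_j(C)$ for large $j$. Since $K_s$ embeds in $M_j$ as an orbifold, $g_j=\sigma_j(\gamma_j)$ for some $\gamma_j$ with $\gamma_jC\cap C\ne\emptyset$. There are finitely many such $\gamma_j$, which gives geometric convergence.
\end{proof}

\section{Deformations of Cusp Groups}\label{sec:algebra}

Here we describe every small deformation of the group of a cusp. Let $t:\R^{n-1}\to\mathfrak{sl}(V)$ be linear with commuting values, and let $v\in V$. The pair $(t,v)$ is {\em definite} if there is $\phi\in V^*$ with
$$\phi(v)=0,\qquad\phi(t(u)v)=0,\qquad\phi(t(u)^2v)>0\quad\text{for all }u\ne0.$$
This says that $u\mapsto[\exp(t(u))v]$ is a Hessian-convex immersion near $0$. It implies that $v$ and the vectors $t(u)v$ span $\ker\phi$. So $\phi$ is unique up to a positive factor, and definiteness is an open condition on such pairs. Let $A$ be the algebra generated by $I$ and the $t(u)$.

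\begin{lemma}[normal forms]\label{normal}
If $(t,v)$ is definite, then $b\mapsto bv$ identifies $A$ with $V$, and $\ker\phi=\R1\oplus t(\R^{n-1})$. There is an isomorphism $A\cong A_0\times\R^k$ in which $\phi=\phi_0+\sum a_ix_i$ with all $a_i>0$. With $a=\sum a_i$, one of the following holds.
\begin{itemize}
\item[(D)] $A_0=\R$ and $\phi_0(w)=-aw$.
\item[(N)] $A_0=\R\oplus Z\oplus\R p$ for a Euclidean space $Z$, possibly zero, with $zz'=\langle z,z'\rangle p$ and $zp=p^2=0$, and $\phi_0(w+z+yp)=y-aw$.
\item[(C)] $A_0=\CC$ and $\phi_0(w)=-a\Re((1+\mathbf i\tau)w)$ for some $\tau\in\R$.
\end{itemize}
\end{lemma}

\begin{proof}
The subspace $Av$ contains $\ker\phi$ and $t(u)^2v$, so $Av=V$. If $bv=0$ then $bV=Abv=0$. Thus $A\cong V$.

Consider the symmetric form $(b,b')\mapsto\phi(bb')$. It is positive definite on $t(\R^{n-1})$. The orthogonal complement of this subspace is a plane containing the null vector $1$, and $1$ is not in the radical because $\phi\ne0$. So the form has signature $(n,1)$.

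Write $A$ as a product of local algebras. The factors are orthogonal, so exactly one of them, $A_0$, fails to be positive definite. A factor with residue field $\CC$ contains a square root of $-1$, and multiplication by it reverses the sign of the form. Such a factor has signature $(d,d)$, so it must be $A_0=\CC$. A positive definite factor has no non-zero element of square zero, so it is a field, and hence is $\R$. Together with $\phi(1)=0$, this gives (D) or (C) when $A_0$ is a field.

Otherwise $A_0$ has residue field $\R$ and maximal ideal $\mathfrak m\ne0$. The orthogonal complement of $\mathfrak m$ in $A_0$ is a one-dimensional ideal $\R p$. It lies in $\mathfrak m$ and is killed by $\mathfrak m$. So $p$ is null, and the form on $\mathfrak m/\R p$ is positive definite. Multiplication by an element of $\mathfrak m$ is nilpotent and self-adjoint on $\mathfrak m/\R p$, hence zero. Thus $\mathfrak m^2\subset\R p$. Non-degeneracy gives $\phi(p)\ne0$. Scale $p$ so that $\phi(p)=1$, and put $Z=\mathfrak m\cap\ker\phi$. This is (N).
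\end{proof}

The eigenvalues of $t$ are real exactly in types (D) and (N). In these types $\exp$ maps $A$ diffeomorphically onto the cone over $O=\{w>0,\ x_i>0\}\subset\Sph^n$. Define the {\em height} by $h(\exp b)=\phi(b)$. This is also well defined in type (C) when $\tau=0$. It is invariant under scaling and under $T=\exp t(\R^{n-1})$, and $\{h=0\}$ is the orbit of $[v]$. Explicitly,
$$h=\sum a_i\log(x_i/|w|)\quad\text{in types (D) and (C)},$$
$$h=y-\tfrac12\|z\|^2+\sum a_i\log x_i\quad\text{in type (N), in the chart }w=1.$$

In types (D) and (N) the formulas show that $\Omega(t):=\{h>0\}$ is a domain. The sets $\{h\ge s\}$ are closed and convex in the chart $w=1$, and they are the horoballs contained in $O$. Each has closure $\{h\ge s\}\cup\Delta$. Here $\Delta\subset\{w=0\}$ is the simplex whose vertices are the idempotents $e_1,\dots,e_k$ of $\R^k$ together with, in type (N), the point $p$.

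In type (C) with $\tau=0$, let $\Omega(t)$ be the {\em tube}
$$\Omega(t)=\Big\{x_i>0,\ |w|<\prod x_i^{a_i/a}\Big\}.$$
It is a domain because the weighted geometric mean is concave. It is the set $\{h>0\}$, if we put $h=\infty$ where $w=0$. In all three cases $\ker\phi$ supports $\Omega(t)$ at $[v]$, and $\phi>0$ on $\Cone\Omega(t)$.

\begin{lemma}[rank one limits]\label{rankone}
In types (D) and (N), let $\Lambda\subset T$ be a lattice. Each map $q\mapsto x_i(q)e_i$ is a limit of positive multiples of elements of $\Lambda$. In type (N) so is the map $q\mapsto w(q)p$.
\end{lemma}

\begin{proof}
These maps are multiplication by $e_i$ and by $p$. Up to scalars, $T$ consists of the elements $\exp b$ with $\phi(b)=0=w(b)$. To obtain $e_i$, let $x_i(b)\to\infty$ with $z(b)=0$. Take the other $x$-coordinates negative in type (D), and zero in type (N). To obtain $p$, let $x_i(b)=-s$ for all $i$ and $z(b)=0$, or let $\|z(b)\|=s$ if $k=0$, and send $s\to\infty$. Now move to lattice points a bounded distance away and pass to a subsequence. This multiplies the limit by a positive number.
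\end{proof}

Now let $B/P$ be a cusp of $M$, and let $[v]\in\partial B$. The logarithms of any finite index subgroup of $\Lambda$ span $t(\R^{n-1})$, so $P$ normalizes $T$. Hence $\hat P=TP$ is a group. It equals $\R^{n-1}\rtimes F$, where $F$ is the finite stabilizer of $v$.

\begin{lemma}\label{hull}
For $\sigma$ near $\rho$, the restriction $\sigma|P$ extends to a homomorphism $\hat\sigma:\hat P\to G$ with $\hat\sigma(u)=\exp t_\sigma(u)$ for $u\in\R^{n-1}$. There is a vector $v_\sigma$, fixed by $\hat\sigma(F)$, such that $(t_\sigma,v_\sigma)$ is definite. These depend continuously on $\sigma$, and $(t_\rho,v_\rho)=(t,v)$.
\end{lemma}

\begin{proof}
Choose a basis $\lambda_l$ of $\Lambda$. Let $t_\sigma(\lambda_l)$ be the principal logarithm of $\sigma(\lambda_l)$, and extend linearly. These logarithms commute and have trace zero, and $\exp t_\sigma=\sigma$ on $\Lambda$. Let $\lambda$ be one of the finitely many $P$-conjugates of a basis element. For $\sigma$ near $\rho$ the eigenvalues of $t_\sigma(\lambda)$ are nearly real, so $t_\sigma(\lambda)$ is the principal logarithm of $\sigma(\lambda)$. It follows that $t_\sigma$ is equivariant under conjugation by $P$. Hence $\hat\sigma(u\gamma)=\exp(t_\sigma(u))\sigma(\gamma)$ is a well-defined homomorphism. Let $v_\sigma$ be the average of the $\hat\sigma(F)$-orbit of $v$.
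\end{proof}

We apply (\ref{normal}) to $(t_\sigma,v_\sigma)$, and use a subscript $\sigma$ for the resulting objects. The group $\hat\sigma(F)$ acts on $V=A_\sigma$ by algebra automorphisms that preserve $\phi_\sigma$. So $\hat\sigma(\hat P)$ preserves $h_\sigma$ and $\Omega(t_\sigma)$ whenever they are defined.

In type (C) write $t_\sigma(u)=(\omega(u),\xi_1(u),\dots,\xi_{n-1}(u))$. These coordinates satisfy
$$\sum a_i\xi_i=a(\Re\omega-\tau\Im\omega).$$
Since $t_\sigma$ has trace zero, the map that sends $u$ to $\Im\omega(u)$ and to the class of $\xi(u)$ modulo $(1,\dots,1)$ is an isomorphism. So there is exactly one $m$ with $\Im\omega(m)=2\pi$ and all $\xi_i(m)$ equal. The meridians are $\pm m$, and $P$ preserves this pair. We have $\Re\omega(m)-\xi_i(m)=2\pi\tau$. Therefore $\hat\sigma(m)=I$ if and only if $\tau=0$, and in that case the kernel of $\hat\sigma|\R^{n-1}$ is $\Z m$.

\begin{lemma}[spirals are not convex]\label{spiral}
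If $t_\sigma$ has type (C) and $\sigma(\Lambda)$ preserves a domain, then $\tau=0$.
\end{lemma}

\begin{proof}
If $\tau\ne0$, the open cone of those $u$ with $\Re\omega(u)>\max\xi_i(u)$ contains $m$ or $-m$. The lattice points in a non-empty open cone generate $\Lambda$. Some basis element has $0<|\Im\omega(\lambda_l)|<\pi$. So there is a lattice point $\lambda$ in the cone for which $e^{\omega(\lambda)}$ is not a positive real number. Then the spectral radius of $\sigma(\lambda)$ is not an eigenvalue. This is impossible for a linear map that preserves a closed convex cone with interior and containing no line \cite{Bir}.
\end{proof}

\begin{lemma}[stability]\label{stable}
A cusp of type (D) is real for all $\sigma$ near $\rho$. Suppose $\sigma_j\to\rho$, and a cusp $B/P$ of either type is real or closes up for each $\sigma_j$. Then $\Omega(t_{\sigma_j})\to\interior B$, and $\sigma_j|P$ converges geometrically.
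\end{lemma}

\begin{proof}
Abbreviate the subscript $\sigma_j$ to $j$. In type (D) the $n+1$ characters of $t$ are real and distinct. So the same is true of $t_\sigma$, and the normal form varies continuously with $\sigma$. This gives the first assertion, and the convergence of domains in type (D).

Suppose $t$ has type (N). Every point of $B$ is a convex combination of finitely many points of the orbit of $v$, so it is a limit of points of $\Omega(t_j)$. Conversely, every limit point $[q]$ of the $\Omega(t_j)$ lies in the closed convex set
$$\{[q]:\phi(gq)\ge0\text{ for all }g\in T\}.$$
By (\ref{rankone}) this set lies in $w\ge0$. In the chart $w=1$ it is the intersection of the tangent half-spaces of $B$, which is $B$. So the set is $\cl B$, and the domains converge.

Now suppose $\sigma_j(\gamma_j)$ is bounded along a subsequence, with $\gamma_j\in P$. We must find $\gamma\in P$ with $\sigma_j(\gamma_j)=\sigma_j(\gamma)$ infinitely often. Since $\Lambda$ has finite index, we may assume that $\gamma_j\in\Lambda$ and $\sigma_j(\gamma_j)\to g$. Then $g$ commutes with $A$, so $g\in A$. Also $g$ preserves $\Omega(t)$, so $g=g\cdot1$ is an invertible element of $A$ in the frontier of $\Cone\Omega(t)$. The points of $\Delta$ are not invertible and $\det g=1$. Hence $g=\exp t(u)$ for some $u$.

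The logarithm $b_j$ of $\sigma_j(\gamma_j)\exp(-t_j(u))$ tends to $0$. It lies in $A_j$, has trace zero, and satisfies $\phi_j(b_j)=h_j(\exp b_j)=0$. So $b_j=t_j(u_j)$ with $u_j\to0$. Then $\gamma_j-u-u_j$ is in the kernel of $\hat\sigma_j|\R^{n-1}$, which by hypothesis is contained in $\Lambda$. Thus $u+u_j\in\Lambda$. It follows that $u\in\Lambda$, that $u_j=0$ for large $j$, and that $\sigma_j(\gamma_j)=\sigma_j(u)$.
\end{proof}

\section{Dehn Filling}\label{sec:filling}

We first record what happens when a convex deformation fails to close up.

\begin{lemma}[extra translations]\label{extra}
Suppose $\sigma_j\to\rho$ are convex, and some cusp is neither real nor closes up for any $\sigma_j$. Then, along a subsequence, elements of $\sigma_j(\Lambda)$ converge to an element of $T\setminus\Gamma$.
\end{lemma}

\begin{proof}
By (\ref{spiral}) the meridian $m_j$ satisfies $\hat\sigma_j(m_j)=I$, so $m_j\notin\Lambda$. In a basis of $\Lambda$, some multiple of $m_j$ has a coordinate at distance at least $1/3$ from $\Z$. So there are $u_j\in\Lambda+\Z m_j$ that subconverge to some $u\notin\Lambda$. Then $\hat\sigma_j(u_j)\in\sigma_j(\Lambda)$ converges to $\exp t(u)$. An element of $\Gamma\cap T$ preserves $B$, so $\Gamma\cap T=\Lambda$ and $\exp t(u)\notin\Gamma$.
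\end{proof}

\begin{proof}[Proof of (\ref{filling})]
Part (1) follows from (\ref{hull}) and the discussion after it, and (2) is (\ref{spiral}).

For (3), it suffices to show that if $\sigma_j\to\rho$ satisfy the hypothesis, then the conclusion holds for large $j$. In each cusp $B/P$, take the end to be $\{h\ge1\}/P$, with the level sets of $h$ as cross-sections, and take $\Omega_i=\interior B$. By (\ref{stable}) the hypotheses of (\ref{extension}) hold with $\Omega_{ij}=\Omega(t_{\sigma_j})$.

We choose a comparison sequence that respects heights. Let $u_l$ be an orthonormal basis for an $F$-invariant inner product on $\R^{n-1}$. Put $\nu_\sigma=\sum t_\sigma(u_l)^2$, which commutes with $\hat\sigma(\hat P)$, and scale $\phi_\sigma$ so that $\phi_\sigma(\nu_\sigma)=1$. Define
$$\Psi_\sigma:\R^{n-1}\times\R\times\R\to V,\qquad\Psi_\sigma(u,s,s')=e^{s'}\exp(t_\sigma(u)+s\nu_\sigma)v_\sigma.$$
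This map is $\hat\sigma$-equivariant for the affine action of $\hat P$ on the first factor, and $h_\sigma\circ\Psi_\sigma=s$. Also $\Psi_\rho$ is a diffeomorphism onto $\Cone O$. The maps $\Psi_{\sigma_j}\Psi_\rho^{-1}$ are homogeneous and equivariant for $P$, and they converge to the identity. Interpolate between these maps and any comparison sequence, using a cut-off function of $h$, and extend equivariantly. This gives a comparison sequence that equals $\Psi_{\sigma_j}\Psi_\rho^{-1}$ over $\{h\ge1\}$.

Apply (\ref{glue}). Writing $\sigma=\sigma_j$, the piece attached to a given cusp is
$$Y=\{h_\sigma\ge1+r\}/\sigma(P),$$
and its boundary is identified with $\R^{n-1}/P$ by $\Psi_\sigma$. If the cusp is real, then $Y$ is a cusp diffeomorphic to the original one. If it closes up, then
$$(w,x)\longmapsto\Big(w\big/\prod x_i^{a_i/a},\ [x]\Big)$$
identifies $\{h_\sigma\ge1+r\}$ with the product of a closed disc and an open $(n-2)$-simplex. The group $\sigma(P)\cong P/\Z m$ preserves this product, and acts on the disc by orthogonal maps. The flow $\hat\sigma(sm)$ fixes the simplex and turns the disc once. So attaching $Y$ is Dehn filling along $m$. This proves (3).

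By (\ref{glue}) the same $\sigma_j$ are convex and converge geometrically on $\Gamma$. Conversely, geometric convergence implies that every limit of elements of $\sigma_j(\Gamma)$ lies in $\Gamma$. So if the $\sigma_j$ are also convex, then (\ref{extra}) shows that each cusp is real or closes up for large $j$.
\end{proof}

\section{Invariant Domains}\label{sec:domains}

The goal of this section is to understand the groups that contain $\Gamma$ and preserve a domain. Throughout, $M$ is cusped and has at least one cusp of type (N). We also assume that $\Gamma$ is not virtually abelian, or that $\partial M=\emptyset$. The symbols $B$, $P$, $\Lambda$, $T$, $O$, $\Delta$, $h$ refer to one cusp at a time.

\begin{lemma}[sandwich]\label{sandwich}
Suppose $\Omega'$ is a $\Lambda$-invariant domain that meets $O$. Then every $x_i$ is positive on $\Omega'$, and $\Delta\subset\cl\Omega'$. In type (N) there is $s$ with $\{h\ge s\}\subset\Omega'\subset\{h\ge-s\}$.
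\end{lemma}

\begin{proof}
By (\ref{rankone}), $\cl\Omega'$ contains each vertex of $\Delta$. If $x_i$ took a negative value on $\Omega'$, then $\cl\Omega'$ would also contain $-e_i$. So $x_i>0$ on the open set $\Omega'$. In type (N) the same argument gives $w>0$.

Now work in type (N), in the chart $w=1$. The set $\Omega'$ is stable under increasing $y$, and it contains no complete line. Its projection to the coordinates $(x,z)$ is convex, and contains a translate of a lattice in the coordinates $(\log x,z)$. Every point of $\R_+^k\times Z$ has points of this translate in each orthant around it, so the projection is all of $\R_+^k\times Z$. Thus $\Omega'$ is the region above the graph of a convex function on $\R^k_+\times Z$. On this graph $h$ is continuous and $\Lambda$-periodic, hence bounded.
\end{proof}

In particular $\Omega\subset O$ for every cusp. In type (D) this holds because $B$ is closed in $\Omega$, so that $\Omega$ misses $\Delta$.

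\begin{lemma}[irreducibility]\label{irreducible}
No finite index subgroup of $\Gamma$ preserves a subspace $0\ne U\subsetneq V$. Every $\Gamma$-invariant domain meets $\Omega$ or $-\Omega$.
\end{lemma}

\begin{proof}
Fix a cusp of type (N). First we check that $\Gamma\ne P$, which needs proof only when $\partial M=\emptyset$. If $\Gamma=P$, any other cusp would have the same group $T$ and a horoball in $O$, which would meet $B$. So there is only one end, and $h$ attains a minimum on $\Omega$. This is impossible, since $\Omega$ is open and $h$ has no critical point.

Choose $\gamma\in\Gamma\setminus P$, so that $B\cap\gamma B=\emptyset$. {\bf Claim.} $\Delta\cap\gamma\Delta=\emptyset$.

Suppose $[q]$ lies in both, and take $b\in\Cone B$ and $b'\in\Cone\gamma B$. The rays $b+sq$ and $b'+sq$, for $s\ge0$, stay in $\Cone B$ and $\Cone\gamma B$ respectively, and remain a bounded Hilbert distance apart. But $h(b+sq)\to\infty$, so the distance from the first ray to $\Omega\setminus B$ tends to infinity. This proves the claim.

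Suppose $U$ is invariant under a finite index subgroup. Then $U$ is invariant under $T$, so it is an ideal of $A$. The maximal ideals of $A$ are the kernels of $w$ and of the $x_i$. By (\ref{sandwich}) it follows that $U$ meets $\cl\Omega$ only in $\Delta$. The minimal ideals of $A$ are spanned by the vertices of $\Delta$. Applying this to $\gamma A\gamma^{-1}$ shows that $U$ contains a vertex of $\gamma\Delta\subset\cl\Omega$. This contradicts the claim.

By (\ref{rankone}) the closure of an invariant domain contains $p$ or $-p$. Up to sign it therefore contains the convex hull of $\Gamma p$. This hull lies in $\cl\Omega$, and it has non-empty interior by irreducibility.
\end{proof}

\begin{lemma}[deep limits]\label{deep}
Suppose $\Omega'$ is a $\Gamma$-invariant domain with $\{h\ge s\}\subset\Omega'\subset O$ for some cusp and some $s$. Suppose $h(g_lq_l)\to\infty$, where $g_l\in\Aut(\Omega')$ and the $q_l$ lie in a compact subset of $\Omega'$. Then $\Omega'$ is an ellipsoid, and the cusp has type (N) with $k=0$.
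\end{lemma}

\begin{proof}
Put $r_l=h(g_lq_l)$. In type (D), let $f_l$ be the diagonal map that takes $g_lq_l$ to $[1]$. It lowers heights by $r_l$, so $f_l\Omega'$ converges to the simplex $L=O$.

In type (N), use $T$ to move $g_lq_l$ to the point with $x_i=1$, $z=0$ and $y=r_l$. Then apply $(x,z,y)\mapsto(x,z/\sqrt{r_l},y/r_l)$, and call the composition $f_l$. For any fixed $s'$, it takes $\{h\ge s'\}$ to
$$\Big\{y\ge\tfrac12\|z\|^2+r_l^{-1}\big(s'-\sum a_i\log x_i\big)\Big\}.$$
By (\ref{sandwich}), $f_l\Omega'$ converges to $L=\{x_i>0,\ y>\|z\|^2/2\}$.

In both cases $f_lg_lq_l$ is a fixed point of $L$, independent of $l$. By (B), the maps $f_lg_l$, scaled to lie in $G$, subconverge to a projective map of $\Omega'$ onto $L$. If $k\ge1$, then $\cl L$ has a non-empty finite set of isolated extreme points. The corresponding points of $\cl\Omega'$ are permuted by $\Gamma$, contrary to (\ref{irreducible}). So $k=0$ and $L$ is an ellipsoid.
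\end{proof}

\begin{lemma}[automorphisms]\label{aut}
If $\Omega'$ is a $\Gamma$-invariant domain, then $\Aut(\Omega')$ is discrete or $\Omega'$ is an ellipsoid. In the second case each cusp of type (N) is a cusp of the hyperbolic space $\Omega'$ up to sign, and $\Gamma$ acts irreducibly on the Lie algebra of $\Aut(\Omega')$.
\end{lemma}

\begin{proof}
By (\ref{irreducible}) we may assume that $\Omega'$ meets $\Omega$. Fix a cusp of type (N), and take $s$ from (\ref{sandwich}). Let $H$ be the identity component of $\Aut(\Omega')$.

Suppose that for every $r$, some $H$-orbit meets both $\{h\ge r\}$ and $\{h=s\}$. Since $\Lambda$ acts cocompactly on $\{h=s\}$, the domain $\Omega'$ is an ellipsoid by (\ref{deep}). Otherwise, for some $r$, the $H$-invariant set $H\cdot\{h\ge r\}$ is contained in $\{h\ge s\}$. Its closure meets $\Fr\Omega'$ exactly in $\Delta$. So $H$ preserves $\Delta$, and being connected it fixes $p$. As $\Gamma$ normalizes $H$, every vector in $\Gamma p$ is a common eigenvector of $H$. These vectors span $V$, so $V$ is a direct sum of weight spaces of $H$, and $\Gamma$ permutes them. By (\ref{irreducible}) there is only one, so $H$ is trivial.

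If $\Omega'$ is an ellipsoid, then $H$ is transitive, so $k=0$ by (\ref{deep}). Thus $T$ is unipotent of dimension $n-1$. It lies in $H$, because its Lie algebra is spanned by logarithms of unipotent elements of $H$. So $T$ is the horospherical subgroup of $H$ that fixes $p$. If $\gamma p\ne p$, then $T$ and $\gamma T\gamma^{-1}$ generate $H$. A $\Gamma$-invariant subspace of the Lie algebra is invariant under both groups. It is therefore an ideal in the simple Lie algebra $\mathfrak{so}(n,1)$.
\end{proof}

\begin{proposition}[discrete overgroups]\label{overgroup}
Suppose $\partial M=\emptyset$ and $n\ge3$. Let $\Omega^+$ be a domain that meets $\Omega$, and let $\Gamma^+$ be a discrete group with $\Gamma\subset\Gamma^+\subset\Aut(\Omega^+)$. Let $\Omega'$ be the component of $\Gamma^+\Omega$ that contains $\Omega$, and let $\Gamma'$ be its stabilizer in $\Gamma^+$. Then:
\begin{itemize}
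\item[(1)] $\Omega'$ is a domain, $M'=\Omega'/\Gamma'$ is cusped, and $M\to M'$ is onto.
\item[(2)] If $M$ has no cusp of type (D), then $\Omega'=\Omega$ and $|\Gamma':\Gamma|<\infty$.
\item[(3)] If $\Omega^+$ is an ellipsoid, then $\Omega=\Omega^+$ and $M$ has finite hyperbolic volume.
\end{itemize}
\end{proposition}

\begin{proof}
Let $X$ be the complement in $\Omega$ of the interiors of the horoballs that cover the cusps. Then $X/\Gamma$ is compact. Given $q\in\Fr\Omega$, consider a ray in $\Omega$ that ends at $q$. Either it eventually stays in one horoball, and then $q$ lies in the corresponding simplex $\Delta$; or

\smallskip
$(*)$ there are $\gamma_l\in\Gamma$, and points $q_l$ in a compact subset of $X$, with $\gamma_lq_l\to q$.
\smallskip

{\bf Claim 1.} {\em We have $\Omega\subset\Omega^+$. The set $\Omega^+\cap\Fr\Omega$ is a union of sets $\interior\Delta=\Omega^+\cap\{w=0\}$ that belong to cusps of type (D).}

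Let $q$ be an extreme point of $\cl\Omega$, and fix $o\in\Omega\cap\Omega^+$. If $(*)$ holds, then $d_\Omega(\gamma_lo,\gamma_lq_l)$ is bounded, and since $q$ is extreme it follows that $\gamma_lo\to q$. Otherwise $q$ is a vertex of some $\Delta$, and (\ref{sandwich}) applies. In both cases $q\in\cl\Omega^+$. Hence $\Omega\subset\Omega^+$.

If $q\in\Omega^+\cap\Fr\Omega$, then $(*)$ fails, because $\Gamma$ acts properly on $\Omega^+$. So $q$ lies in some $\Delta$. By (\ref{sandwich}) the cusp has type (D), and $\cl\Omega^+\cap\{w=0\}=\Delta$. This proves Claim 1.

In type (D) the simplex $\Delta$ has dimension $n-1\ge2$, and by (\ref{sandwich}) its boundary lies in $\Fr\Omega^+$. So if $\Omega^+$ is an ellipsoid, there is no cusp of type (D). Then Claim 1 and (\ref{aut}) give (3).

Call the open simplices in Claim 1, and their images under $\Gamma^+$, {\em walls}. Each wall is a hyperplane section of $\Omega^+$, and its stabilizer acts cocompactly on it. There are finitely many orbits of walls, so the walls form a locally finite family in $\Omega^+$.

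{\bf Claim 2.} {\em Distinct walls are disjoint.}

Suppose another wall meets the wall $\interior\Delta=\Omega^+\cap\{w=0\}$. Then it has vertices $q_+$ and $q_-$ with $w(q_+)>0>w(q_-)$. Since $n\ge3$, the edge $[q_-,q_+]$ lies in $\Fr\Omega^+$. So it crosses $\{w=0\}$ at a point of $\partial\Delta$, where some $x_i$ vanishes. As $x_i\ge0$ on $\cl\Omega^+$, we get $x_i(q_\pm)=0$. Choose $\lambda\in\Lambda$ whose eigenvalue on the $w$-axis exceeds its eigenvalue on the $x_{i'}$-axis for every $i'\ne i$. This is possible because the only constraint on $T$ is $\sum a_i\log(x_i/w)=0$. Then $\lambda^lq_+$ and $\lambda^lq_-$ converge to antipodal points on the $w$-axis. This contradicts proper convexity, and proves Claim 2.

{\bf Claim 3.} {\em $\Omega'$ is convex.}

By Claims 1 and 2, a wall that meets a translate of $\Omega$ is contained in that translate. Let $q\in\Omega^+\cap\Fr\Omega'$. If $q$ were on no wall, a small ball about $q$ would miss all walls and would meet a translate of $\Omega$ contained in $\Omega'$. It would then lie in that translate, which is absurd. So $q$ is on a wall, and this wall misses $\Omega'$. Thus $\Omega'$ is a component of the complement in $\Omega^+$ of a family of hyperplanes. This proves Claim 3.

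An element of $\Gamma^+$ that takes $\Omega$ into $\Omega'$ lies in $\Gamma'$. Hence $\Omega'=\Gamma'\Omega$, and $M\to M'$ is onto.

{\bf Claim 4.} {\em $M'$ is cusped.}

Consider a cusp $B/P$ of $M$. If it has type (D) and $\interior\Delta\subset\Omega'$, then $\Lambda$ acts cocompactly on $B\cup\interior\Delta$. So this cusp has relatively compact image in $M'$. For every other cusp, $B\subset\Omega'\subset O$ and $B$ is closed in $\Omega'$.

For such a cusp, some horoball $B^-\subset\interior B$ misses $\Gamma'X$. If $\Omega'$ is not an ellipsoid, this follows from (\ref{deep}). If it is, then (3) applied to $\Omega'$ shows that $\Gamma$ is a lattice. Then $\Gamma$ has finite index in $\Gamma'$ and $\Gamma'X/\Gamma$ is compact, so $B^-$ exists in this case too.

Let $U$ be the component of $\Omega'\setminus\Gamma'X$ that contains $B^-$, and let $P'$ be its stabilizer in $\Gamma'$. Then $B^-\subset U\subset B$ and $P\subset P'$. The frontier of $U$ in $\Omega'$ is non-empty and lies in $B\setminus\interior B^-$, so $\Lambda$ acts cocompactly on it. As $P'$ acts properly on this frontier, $\Lambda$ has finite index in $P'$. Hence $P'$ normalizes $T$. An element $g\in P'$ therefore takes $B^-$ to a horoball for $T$ in $O$. These horoballs are nested, and a power of $g$ lies in $\Lambda$, so $gB^-=B^-$. Thus $B^-/P'$ is a cusp embedded in $M'$.

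Suppose two cusps of $M$ give components $U$ in the same $\Gamma'$-orbit. Then the same reasoning shows that the resulting cusps of $M'$ are nested, and we keep the larger one. The complement of the remaining cusps is relatively compact in $M'$. This proves Claim 4, and (1).

If there is no cusp of type (D), then there are no walls, so $\Omega=\Omega'=\Omega^+$. The set $\Gamma'X$ misses every $B^-$, so $\Gamma'X/\Gamma$ is compact. As $\Gamma'$ acts properly, this gives (2).
\end{proof}

\section{Convex Representations Near the Holonomy}\label{sec:main}

We use the Chabauty topology, in which the closed subgroups of $G$ form a compact space, and three standard results.
\begin{itemize}
\item The identity component of a limit of discrete subgroups of $G$ is nilpotent. This follows from the Zassenhaus lemma; see \cite[\S4.1]{Th2}.
\item A Lie subalgebra close to a semisimple subalgebra of the same dimension is conjugate to it by an element close to the identity \cite{Rich}.
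\item For $n\ge4$, every representation into $\mathrm O(n,1)$ close to the inclusion of a lattice is conjugate to the inclusion \cite{GR}.
\end{itemize}

\begin{proof}[Proof of (\ref{main}) and (\ref{discrete})]
Representations as in (a) or (b) of (\ref{main}) are clearly convex. For the remaining assertions it suffices to take convex representations $\sigma_j\to\rho$, and to prove the conclusions along a subsequence.

If $M$ has no cusp of type (N), then every cusp is real for large $j$ by (\ref{stable}). By (\ref{filling}), $\sigma_j$ is then discrete and satisfies (a) with $M'=M$. So we may assume the hypotheses of Section \ref{sec:domains}.

Let $\sigma_j$ preserve the domain $\Omega_j$, and let $G_j$ be the closure of $\sigma_j(\Gamma)$. Pass to a subsequence so that $G_j\to G_\infty$, and so that the closed cones over the $\Omega_j$ converge. The limit is a non-zero, $\Gamma$-invariant, closed convex cone contained in a half-space. Its span and its maximal linear subspace are invariant, so by (\ref{irreducible}) they are $V$ and $0$. Thus $\Omega_j$ converges to a domain $\Omega^+$, and
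$$\Gamma\subset G_\infty\subset\Aut(\Omega^+).$$
After changing signs we may assume, by (\ref{irreducible}), that $\Omega^+$ meets $\Omega$.

{\bf Non-discrete case.} Suppose $G_\infty$ is not discrete. By (\ref{aut}), $\Omega^+$ is an ellipsoid. The Lie algebra of $G_\infty$ is non-zero and $\Gamma$-invariant, so it is $\mathfrak{so}(n,1)$. This is not nilpotent, so $G_j$ is not discrete for large $j$. Along a subsequence, the Lie algebras of the $G_j$ have constant dimension and converge. The limit is a non-zero $\Gamma$-invariant subalgebra of $\mathfrak{so}(n,1)$, and so equals $\mathfrak{so}(n,1)$. Hence the Lie algebra of $G_j$ is $g_j\,\mathfrak{so}(n,1)\,g_j^{-1}$ with $g_j\to I$.

The normalizer of $\mathfrak{so}(n,1)$ in $G$ is $\mathrm O(n,1)$. So $g_j^{-1}\sigma_jg_j$ takes values in $\mathrm O(n,1)$ and converges to $\rho$. It follows that $\sigma_j$ preserves the ellipsoid $g_j\Omega^+$ for large $j$. This is the exception allowed in (\ref{discrete}).

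In the setting of (\ref{main}), $M$ is hyperbolic of finite volume by (\ref{overgroup})(3), applied with $\Gamma^+=\Gamma$. If $n=3$ we have (b). If $n\ge4$, then $\sigma_j$ is conjugate to $\rho$, and (a) holds with $M'=M$.

{\bf Discrete case.} Suppose $G_\infty$ is discrete. Then there is a neighborhood of $I$ that meets $G_j$ only in $I$ for all large $j$. Otherwise, powers of small elements of $G_j$ would accumulate at non-trivial elements of $G_\infty$ arbitrarily close to $I$. Thus $G_j=\sigma_j(\Gamma)$ is discrete, which completes the proof of (\ref{discrete}).

Now assume the hypotheses of (\ref{main}). Apply (\ref{overgroup}) with $\Gamma^+=G_\infty$ to obtain a cusped orbifold $M'=\Omega'/\Gamma'$. The group $\Gamma'$ is finitely presented. For each generator $\gamma$, choose $\sigma_j'(\gamma)\in G_j$ converging to $\gamma$. Each relator gives elements of $G_j$ that tend to $I$, and these equal $I$ for large $j$. So we obtain homomorphisms $\sigma_j':\Gamma'\to G_j$ that converge to the inclusion. For the same reason $\sigma_j'=\sigma_j$ on a finite generating set of $\Gamma$, and hence on $\Gamma$. Each $\sigma'_j$ is convex, because $G_j$ preserves $\Omega_j$.

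Suppose some cusp of $M'$ is neither real nor closes up, for infinitely many $\sigma_j'$. By (\ref{extra}), $G_\infty$ contains an element of its translation group that is not in $\Gamma'$. But this element preserves a horoball in $\Omega'$. It therefore preserves the component $\Omega'$ of $G_\infty\Omega$, and so it does lie in $\Gamma'$. Hence for large $j$ every cusp of $M'$ is real or closes up.

By (\ref{filling}), $\sigma_j'$ is the holonomy of a properly convex structure on a Dehn filling of $M'$. This is (a), and the last sentence of (\ref{main}) follows from (\ref{overgroup})(2).
\end{proof}

The proof gives a purely peripheral criterion in an important case. Suppose $M$ is as in (\ref{main}), has finite volume, covers no other orbifold, and is not a hyperbolic $3$-orbifold. Then $M'=M$ above. So a representation near $\rho$ preserves a domain if and only if each cusp is real or closes up.

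\end{document}
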